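\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\md}[1]{\,(\mathrm{mod}\ #1)}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Longer twists in the second moment]{Longer twists in the second moment of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate the second moment of Dirichlet $L$-functions to a prime modulus $q$, weighted by the square of an arbitrary Dirichlet polynomial of length $q^\kappa$, for every $\kappa<1/2+25/896=0.5279\ldots$. The previous range, due to Bui, Pratt, Robles and Zaharescu, was $\kappa<1/2+1/202=0.5049\ldots$. We also show that, for any given coefficients, the asymptotic formula holds in the whole conjectured range $\kappa<1$ for almost all primes $q$, with a power saving in the number of exceptions.
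\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a large prime, fix $0<\kappa<1$, and put
\[
A(\chi)=\sum_{a\le q^\kappa}\frac{\alpha_a\chi(a)}{\sqrt a},
\]
where the complex numbers $\alpha_a\ll_\eps a^\eps$ are otherwise arbitrary. This paper concerns the mean value
\[
I_{\alpha,\beta}=\frac1{\varphi^+(q)}\ \sideset{}{^+}\sum_{\chi\md q}L(\tfrac12+\alpha,\chi)L(\tfrac12+\beta,\overline\chi)|A(\chi)|^2 .
\]
The sum is over the $\varphi^+(q)=(q-3)/2$ even primitive characters, and the shifts satisfy
\begin{equation}\label{shifts}
\mathrm{Re}(\alpha),\mathrm{Re}(\beta)\ll(\log q)^{-1},\qquad \mathrm{Im}(\alpha),\mathrm{Im}(\beta)\ll\log q .
\end{equation}
For every $\kappa<1$ one expects $I_{\alpha,\beta}$ to be close to
\[
\mathcal M_{\alpha,\beta}=\sum_{\substack{da,db\le q^\kappa\\(a,b)=1}}\frac{\alpha_{da}\overline{\alpha_{db}}}{d}\bigg(\frac{\zeta(1+\alpha+\beta)}{a^{1+\beta}b^{1+\alpha}}+X_{\alpha,\beta}\frac{\zeta(1-\alpha-\beta)}{a^{1-\alpha}b^{1-\beta}}\bigg),
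\]
where
\[
X_{\alpha,\beta}=\Big(\frac q\pi\Big)^{-\alpha-\beta}\frac{\Gamma(\frac{1/2-\alpha}2)\Gamma(\frac{1/2-\beta}2)}{\Gamma(\frac{1/2+\alpha}2)\Gamma(\frac{1/2+\beta}2)} .
\]
This is the $q$-analogue of a conjecture of Balasubramanian, Conrey and Heath-Brown \cite{BCH}. It implies the Lindel\"of bound for $L(\frac12,\chi)$.

The range $\kappa<1/2$ goes back to Iwaniec and Sarnak \cite{IS}. Duke, Friedlander and Iwaniec \cite{DFI1} obtained an upper bound slightly beyond it, and Conrey, Iwaniec and Soundararajan \cite{CIS} treated all $\kappa<1$ after summing over $q$. For an individual prime, Bui, Pratt, Robles and Zaharescu \cite[Theorem 1.1]{BPRZ} proved the asymptotic formula for $\kappa<1/2+1/202$. To our knowledge this has remained the largest range.

Let $0\le\vartheta\le7/64$ be such that $|\lambda_\pi(p)|\le2p^\vartheta$ for every unitary cuspidal automorphic representation $\pi$ of $\GL$ over $\mathbb Q$ and every unramified prime $p$. Kim and Sarnak \cite{KS} proved that $\vartheta=7/64$ is allowed. Our main result is as follows.

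\begin{theorem}\label{mthm}
Let $q$ be prime, let $\alpha,\beta$ satisfy \eqref{shifts}, and let
\[
\kappa<\frac12+\frac{1-2\vartheta}{28}.
\]
Then $I_{\alpha,\beta}=\mathcal M_{\alpha,\beta}+O(q^{-\delta_0})$ for some $\delta_0>0$. In particular, this holds unconditionally for $\kappa<1/2+25/896$.
\end{theorem}

The excess over $1/2$ is more than five times that in \cite{BPRZ}. The theorem also contains \cite[Theorem 1.2]{BPRZ}, which assumes that the coefficients factor and reaches at most $1/2+1/38$. Under the Ramanujan conjecture our range becomes $\kappa<15/28$.

We have not been able to reach $\kappa<1$ for every prime. The generalized Riemann hypothesis, which is not used here, gives $I_{\alpha,\beta}\ll q^\eps$ in that range, but we see no way to deduce the asymptotic formula from it. We do obtain the full range for almost all primes.

\begin{theorem}\label{thm2}
Fix $1/2\le\kappa<1$ and $0<\delta<(1-\kappa)/2$. Let $Q$ be large. Suppose that the coefficients $\alpha_a\ll_\eps a^\eps$ are supported on $a\le Q^\kappa$, and that they and the shifts are the same for all $q\in[Q,2Q]$. Then
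\[
I_{\alpha,\beta}=\mathcal M_{\alpha,\beta}+O(Q^{-\delta})
\]
for all but $O_\eps(Q^{2\kappa-1+4\delta+\eps})$ primes $q\in[Q,2Q]$.
\end{theorem}

\subsection{Comparison with earlier methods}

The problem is to count solutions of $am\equiv bn\md q$ with arbitrary weights on $a,b$ and smooth weights on $m\asymp M$, $n\asymp N$. Poisson summation turns the count into a sum of Kloosterman fractions $e(qrh\overline a/b)$.

Such sums are estimated by the amplification method of Duke, Friedlander and Iwaniec \cite{DFI2}, as refined by Bettin and Chandee \cite{BC}. Dong, Robles and Zeindler \cite{DRZ} and Pascadi \cite{P} recently brought spectral theory into this method. For the zeta-function they raised the exponent $17/33$ of Bettin, Chandee and Radziwi\l\l\ \cite{BCR} to $14/27$ and $207/389$ respectively. The $q$-aspect has two further difficulties: the numerators contain the large prime $q$, and $am$ and $bn$ need not have the same size.

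We use the same amplifier, in the residue class form found in \cite{P}, but we never separate the numerators $rh$. The correlation sum that arises is the value at one point of a Hecke operator applied to a function on a congruence quotient of $\SL(\R)$. The amplifier primes make the four factors of this function independent, so its $L^2$-norm is easy to bound. This retains square-root cancellation in $r$ and $h$, a possibility raised in a footnote of \cite{P}. The direct use of Hecke operators in place of sums of Kloosterman sums is in the spirit of Clozel, Oh and Ullmo \cite{COU} and of Grimmelt and Merikoski \cite{GM}.

The resulting bound deteriorates as $N/M$ grows, and the critical range in \cite{BPRZ} has $M$ very small. When $M$ is small we first apply Cauchy's inequality to the variable $am$. This replaces the congruence by a balanced one with an additive twist, which we treat either by the same amplified bound or by an elementary count taken from \cite{BPRZ}.

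\begin{remark}
We write $Y\prec Z$ if $|Y|\ll_\eps q^\eps Z$ for every $\eps>0$, and $a\sim A$ for $A\le a<2A$. Quantities that are $O_C(q^{-C})$ for every $C$ are called negligible and are often omitted. Vectors are rows.
\end{remark}

\section{Initial manipulations}

We begin with two known counting results.

\begin{lemma}\label{known}
\emph{(i)} A convex body of area $V$, symmetric about the origin, contains $O(1+V/V_0)$ primitive vectors of any plane lattice of covolume $V_0$. The mean number over all such lattices is $O(V/V_0)$.

\emph{(ii)} Let $J,J'$ be intervals of integers containing no multiple of the prime $\ell$, and put $E=|J||J'|$. Then $rh\equiv r'h'\md\ell$ has $O(E^2/\ell+E\log^2\ell)$ solutions with $r,r'\in J$ and $h,h'\in J'$.
\end{lemma}

\begin{proof}
In (i), either the lattice points in the body are collinear or there are $O(V/V_0)$ of them. The mean is given by Siegel's theorem \cite{S}. Part (ii) is due to Ayyad, Cochrane and Zheng \cite{ACZ}.
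\end{proof}

Let $\G$ be the set of real $2\times2$ matrices of determinant $q$, which is a scaled copy of $\SL(\R)$, and let $\G(\Z)$ be the set of integer matrices in it. A traceless matrix $X$ acts on functions by $Xf(g)=\frac{d}{dt}f(ge^{tX})|_{t=0}$. An \emph{$(A,B)$-derivative of order $j$} is a product of $j$ of the operators
\[
\sm100{-1},\qquad \tfrac BA\sm0100,\qquad \tfrac AB\sm0010 .
\]

\begin{lemma}[Hecke points]\label{hecke}
Let $q\nmid D$ and $\Omega\ge1$, and let $\GL(\Z/D\Z)$ act from the right on a finite set $\mathcal X$. Let $f:\mathcal X\times\G\to\mathbb C$ be smooth, with bounded derivatives of orders $0,1,2$, and satisfy $f(x\gamma^{-1},\gamma g)=f(x,g)$ for $\gamma\in\SL(\Z)$. Write $\langle\cdot\rangle$ for the mean over $\Gamma(D)\backslash\G$. Suppose that
\[
|\langle f(x,\cdot)\rangle|\le\mu_1,\qquad \langle|\mathcal Df(x,\cdot)|^2\rangle\le\mu_2^2\,\Omega^{2j}
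\]
for all $x$ and all $(1,1)$-derivatives $\mathcal D$ of order $0\le j\le2$. Then for every $x$,
\[
\sum_{\gamma\in\SL(\Z)\backslash\G(\Z)}f(x\gamma^{-1},\gamma)\ll q\mu_1+q^{1/2+\vartheta}|\mathcal X|^{1/2}\Omega^{3/2}\mu_2 .
\]
\end{lemma}

\begin{proof}
The sum has $q+1$ terms. At a cost of $O(q\mu_1)$ we may therefore assume that each $f(x,\cdot)$ has mean zero, as its derivatives automatically do. For $g\in\SL(\R)$ put $F(x,g)=\sum_\gamma f(x\gamma^{-1},\gamma g)$.

Choose all the representatives $\gamma$ congruent to $\gamma_0=\sm100q$ modulo $D$. Then $F(x,\cdot)$ is the image of $f(x\gamma_0^{-1},\cdot)$ under the unnormalized $q$th Hecke operator for $\Gamma(D)$. This operator commutes with $\mathcal D$. On functions of mean zero its $L^2$-norm is at most $2q^{1/2+\vartheta}$, because their spectral expansions contain only cusp forms and unitary Eisenstein series. Hence
\[
\langle|\mathcal DF(x,\cdot)|^2\rangle\ll q^{1+2\vartheta}\mu_2^2\,\Omega^{2j}.
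\]

The function $F$ has the same invariance as $f$, so $\sum_x|\mathcal DF(x,g)|^2$ is left invariant under $\SL(\Z)$. Its integral over a fixed ball around the identity is thus $O(|\mathcal X|q^{1+2\vartheta}\mu_2^2\Omega^{2j})$. Sobolev's inequality on a three-dimensional ball of radius $\asymp1/\Omega$ gives
\[
|F(x,1)|^2\ll\Omega^3\sum_{j\le2}\Omega^{-2j}\sum_{\mathcal D\text{ of order }j}\int_{\text{ball}}|\mathcal DF(x,g)|^2dg,
\]
and the lemma follows.
\end{proof}

Next we express $I_{\alpha,\beta}$ through lattice sums. For a Schwartz function $\Phi$ on $\R^2$ and $g\in\G$ with rows $u,u^*$, put
\[
W_\Phi(r,h;g)=\int_\R\Phi(\tau u+ru^*)e(-h\tau)\,d\tau .
\]
With $n(\xi)=\sm10\xi1$ we have
\begin{equation}\label{freq}
W_\Phi(r,h;n(\xi)g)=e(rh\xi)W_\Phi(r,h;g).
\end{equation}
Given $1\le a,b<q$, take $g\in\G(\Z)$ with top row $u=(a,b)/\gcd(a,b)$. Its rows form a basis of the lattice $\{(n,m):am\equiv bn\md q\}$. Poisson summation in the direction $u$ gives
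\[
\Theta_\Phi(a,b):=\sum_{am\equiv bn\md q}\Phi(n,m)=\sum_{r,h\in\Z}W_\Phi(r,h;g).
\]
Let $K_\Phi(a,b)$ be the sum of the terms with $rh\ne0$, so that
\begin{equation}\label{Kphys}
K_\Phi(a,b)=\sum_{r\ne0}\bigg(\sum_{j\in\Z}\Phi(ju+ru^*)-\int_\R\Phi(\tau u+ru^*)\,d\tau\bigg).
\end{equation}
Define $\Phi^\vee(v)=q^{-1}\int_{\R^2}\Phi(v')e(\det(v,v')/q)\,dv'$. Poisson summation in $r$ gives $\sum_rW_\Phi(r,0;g)=\sum_j\Phi^\vee(ju)$, and so
\begin{equation}\label{decomp}
\Theta_\Phi=K_\Phi+\sum_{j\in\Z}\Phi(ju)+\sum_{j\in\Z}\Phi^\vee(ju)-\int_\R\Phi(\tau u)\,d\tau .
\end{equation}
The involution $\Phi\mapsto\Phi^\vee$ preserves $\Theta_\Phi$ by Poisson summation, and preserves the last integral by Fourier inversion. Hence $K_\Phi=K_{\Phi^\vee}$.

Call an even smooth function $w$ \emph{admissible} if $w(0)=\widehat w(0)=0$ and $w^{(j)}(x)\prec(1+|x|)^{-C}$ for all fixed $j,C$. Then $\widehat w$ is admissible too. For admissible $w_1,w_2$ and $M,N>0$ we take
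\begin{equation}\label{PhiPsi}
\Phi(n,m)=w_1\Big(\frac mM\Big)w_2\Big(\frac nN\Big),\qquad \Psi(v)=\Phi(v)-2\Phi(2v).
\end{equation}
Then
\begin{equation}\label{dual}
\Phi^\vee(n,m)=\frac{MN}q\,\widehat w_1\Big(\frac{nM}q\Big)\widehat w_2\Big(\frac{mN}q\Big),\qquad \Psi^\vee(v)=\Phi^\vee(v)-\tfrac12\Phi^\vee(v/2).
\end{equation}
The function $\Psi$ vanishes at the origin and has integral zero on every line through the origin. With $\|(n,m)\|=|m|/M+|n|/N$, it follows that
\begin{equation}\label{line}
\sum_{j\in\Z}\Psi(jv)\prec(1+\|v\|)^{-C}\qquad(v\ne0).
\end{equation}
For $\|v\|\ge1$ this comes from rapid decay. For $\|v\|<1$ the sum differs from the integral by at most the total variation of $\tau\mapsto\Psi(\tau v)$.

For coefficients $\alpha_a,\beta_b\prec1$ we put
\[
\mathcal S=\frac1{\sqrt{ABMN}}\sum_{a\sim A}\sum_{b\sim B}\alpha_a\beta_bK_\Psi(a,b).
\]

\begin{lemma}[Extraction of the main term]\label{reduce}
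Let $A(\chi)$ have length $P\le q/4$, and suppose that $|1-2^{-\alpha-\beta}|\gg1/\log q$. Then
\[
I_{\alpha,\beta}-\mathcal M_{\alpha,\beta}\prec\frac Pq+\sum_{w_1,w_2}\sum_{A,B}\ \iint_{\substack{MN\le q\\ M,N\ge q^{-10}}}|\mathcal S|\,\frac{dM\,dN}{MN}.
\]
Here $A,B\le P$ run over powers of $2$, the coefficients in $\mathcal S$ are $\alpha_a\sqrt{A/a}$ and $\overline{\alpha_b}\sqrt{B/b}$, and $(w_1,w_2)$ runs over two admissible pairs that depend only on the shifts.
\end{lemma}

\begin{proof}
Fix $V\in C_c^\infty((1,2))$ with $\int V(x)\,dx/x=1$, and put
\[
w_\alpha(x)=|x|^{-1/2-\alpha}\,\frac{V(|x|)-2^{1/2-\alpha}V(2|x|)}{1-2^{1/2-\alpha}} .
\]
This function is admissible, and its Mellin transform satisfies $\widetilde w_\alpha(\frac12+\alpha)=1$. For an even periodic function $\chi$ and $\mathrm{Re}(s)>1$,
\[
\int_0^\infty\sum_{m\in\Z}\chi(m)w_\alpha\Big(\frac mM\Big)\frac{dM}{M^{1+s}}=2\widetilde w_\alpha(s)L(s,\chi).
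\]
The inner sum vanishes for small $M$, and by Poisson summation it decays rapidly for large $M$. So the identity continues to $s=\frac12+\alpha$.

Take $(w_1,w_2)=(w_\alpha,w_\beta)$, put $z=\alpha+\beta$, and write
\[
\mathcal I(F)=\frac12\int_0^\infty\!\!\int_0^\infty F\,\frac{dM\,dN}{M^{3/2+\alpha}N^{3/2+\beta}} .
\]
Orthogonality of characters gives
\[
\mathcal I(\Theta_\Phi(a,b))=\frac2{q-1}\ \sideset{}{^+}\sum_{\chi\md q}\chi(a)\overline\chi(b)L(\tfrac12+\alpha,\chi)L(\tfrac12+\beta,\overline\chi)+O(q^{-1+\eps}).
\]
The error comes from the principal character and from the terms with $q\mid m$ and $q\mid n$. By scaling, $\mathcal I(\Theta_\Psi)=(1-2^{-z})\mathcal I(\Theta_\Phi)$.

We now apply \eqref{decomp} to $\Psi$, assuming as we may that $(a,b)=1$. The integral vanishes, and
\[
\sum_j\Psi(ju)=2\sum_{j\ge1}(-1)^{j-1}\Phi(ju),\qquad \sum_j\Psi^\vee(ju)=-\sum_{j\ge1}(-1)^{j-1}\Phi^\vee(ju/2).
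\]
The local functional equation reads
\[
\int_0^\infty\widehat w_\alpha(x)x^{-1/2-\alpha}dx=\pi^\alpha\,\Gamma(\tfrac{1/2-\alpha}2)\big/\Gamma(\tfrac{1/2+\alpha}2).
\]
Hence for $\tau>0$,
\[
\mathcal I(\Phi(\tau u))=\frac{\tau^{-1-z}}{2a^{1/2+\beta}b^{1/2+\alpha}},\qquad \mathcal I(\Phi^\vee(\tau u))=\frac{X_{\alpha,\beta}\,\tau^{-1+z}}{2a^{1/2-\alpha}b^{1/2-\beta}} .
\]
The two alternating series may be integrated termwise, since pairing consecutive terms gains a factor $1/j$ and gives absolute convergence. We obtain
\[
\mathcal I(\Theta_\Phi)=\frac{\zeta(1+z)}{a^{1/2+\beta}b^{1/2+\alpha}}+\frac{X_{\alpha,\beta}\zeta(1-z)}{a^{1/2-\alpha}b^{1/2-\beta}}+\frac{\mathcal I(K_\Psi)}{1-2^{-z}} .
\]
On summing against the coefficients of $|A(\chi)|^2$, the first two terms give $\mathcal M_{\alpha,\beta}$. This is $\prec1$, so we may replace $2/(q-1)$ by $1/\varphi^+(q)$.

When $MN>q$ we use $K_\Psi=K_{\Psi^\vee}$. By \eqref{dual}, $\Psi^\vee$ is $-MN/(2q)$ times the function $\Psi$ formed from the pair $(\widehat w_\beta(\cdot/2),\widehat w_\alpha(\cdot/2))$ and the lengths $(q/N,q/M)$. Changing variables brings us back to $MN\le q$ with this second pair.

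Finally, suppose that $MN\le q$ and, say, $M\le\min\{N,q^{-10}\}$. Then $\sum_{v\in\Z^2}|\Psi(v)|\prec M^2N$. The sum $\sum_j\Psi^\vee(ju)$ is $\prec M$ by \eqref{dual}, and is $\prec MN/q$ by \eqref{line}. Therefore $K_\Psi\prec(MN)^{1/2}(qM)^{1/2}$, and this region contributes $\prec P/q$.
\end{proof}

\begin{remark}\label{circle}
The difference $I_{\alpha,\beta}-\mathcal M_{\alpha,\beta}$ is holomorphic in $\alpha$. If $\alpha+\beta$ lies within $1/\log q$ of a zero of $1-2^{-z}$, we write the difference as its mean over the circle of radius $2/\log q$ centred at $\alpha$. Lemma \ref{reduce} applies at every point of that circle.
\end{remark}

\section{Main propositions}

In this section and the next, $\kappa$ is as in Theorem \ref{mthm}, and we may assume that $\kappa>1/2$. Put
\[
P=q^\kappa,\qquad L=P^2q^{-1+3\eta},
\]
where $\eta>0$ is fixed and so small that
\begin{equation}\label{param}
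L^6P\le q^{1-2\eta},\qquad q^{\vartheta/2}L^{11/4}P^{3/2}\le q^{1-3\eta}.
\end{equation}
The second condition can be met precisely when $\kappa<(15-2\vartheta)/28$. The first needs only $\kappa<7/13$.

Our first proposition records what the divisor bound gives.

\begin{proposition}\label{prop1}
Let $A,B\le P$ and $q^{-20}\le M,N\le q^{20}$, and let $\Phi$ be as in \eqref{PhiPsi}. Then
\begin{align}
\sum_{a\sim A}\sum_{b\sim B}|K_\Phi(a,b)|&\prec ABMN/q,\label{triv}\\
\sum_{a\sim A}\sum_{b\sim B}\sum_{j}\big(|\Phi(ju)|+|\Phi^\vee(ju)|\big)&\prec AM.\label{diag}
\end{align}
\end{proposition}

\begin{proof}
It is enough to prove \eqref{triv} for coprime $a,b$, since we can then sum over the greatest common divisor. By symmetry let $AM\le BN$. The points in \eqref{Kphys} satisfy $am-bn=qr$, so only $\prec BN/q$ values $r\ne0$ matter. For each of them there are $\prec AM$ choices of $a$ and $m\ne0$. These determine $bn\neq0$, and hence $b$ and $n$ in $\prec1$ ways. The integral in \eqref{Kphys} is $\prec M/B$, which leads to the same total.

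The sum of $|\Phi(ju)|$ counts solutions of $am=bn\ne0$, so it is $\prec AM$. By \eqref{dual}, the same count for $\Phi^\vee$ gives $(MN/q)\cdot Aq/N=AM$.
\end{proof}

The second proposition is the main estimate of the paper.

\begin{proposition}\label{prop2}
Let $q^{1-2\eta}/P\le A,B\le P$ and $\Omega=L\max\{A/B,B/A\}$. Let $k$ be a smooth function on $\G$ such that, for each $g$, the function $\xi\mapsto k(n(\xi)g)$ is a linear combination of the $e(rh\xi)$ with $0<|r|,|h|<L$. Suppose that
\begin{equation}\label{hyp}
\frac1\ell\sum_{c\md\ell}|\mathcal Dk(n(c/\ell)g)|^2\prec\rho\,\Omega^{2j}
\end{equation}
for all primes $\ell\in[L,2L]$, all $g$ with top row in $[A/2,4A]\times[B/2,4B]$, and all $(A,B)$-derivatives $\mathcal D$ of order $0\le j\le2$. For coprime integers $a,b$ let $K(a,b)=k(g)$, where $g\in\G(\Z)$ has top row $(a,b)$. Let $K(a,b)=0$ for all other real $a,b$. Then for $\alpha_a,\beta_b\prec1$,
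\[
\bigg|\sum_{a\sim A}\sum_{b\sim B}\alpha_a\beta_bK(a,b)\bigg|^2\prec\rho AB\,\frac{\max\{A,B\}}{P}\,q^{1-3\eta}.
\]
\end{proposition}

\begin{proof}
Call the double sum $\Sigma$. Since $k(n(1)g)=k(g)$, the function $K$ is well defined. We insert a smooth partition of unity in the top row and alter $A,B$ by bounded factors, so that $k$ is supported on top rows in $[A,\frac54A]\times[B,\frac54B]$. The map $g\mapsto\sm100{-1}g\sm0110$ exchanges the roles of $a$ and $b$, so we may assume that $A\le B$. By \eqref{param},
\begin{equation}\label{sizes}
A\gg L^6,\qquad B/A\ll L,\qquad AB\ll qL .
\end{equation}

\emph{Step 1: the mean square of $K$.} Write
\[
k\big(n(\xi)\sm ay0{q/a}\big)=\sum_{|h|<L^2}c_h(a,y)e(h\xi).
\]
Then $K(a,b)=\sum_hc_h(a,b)e(-qh\overline b/a)$ for coprime $a,b$. Integrating \eqref{hyp} along $n(\xi)$ gives
\[
\sum_h|c_h|^2\prec\rho,\qquad \sum_h|B\,\partial_yc_h|^2\prec\rho\,\Omega^2.
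\]
By completion and Weil's bound, the sum of $e(qh\overline b/a)$ over $b$ in an interval of length at most $B$ is $\prec(h,a)(A^{1/2}+B/A)\ll(h,a)A^{1/2}$. Also $\sum_{0<|h|<2L^2}(h,a)\prec L^2$. Opening the square and using partial summation, Cauchy's inequality and \eqref{sizes}, we get
\begin{equation}\label{meansq}
\sum_{a,b}|K(a,b)|^2\prec\rho AB+\rho L^2\Omega A^{3/2}\ll\rho AB .
\end{equation}

\emph{Step 2: amplification.} Let $\mathcal L$ be the set of primes in $[L,\frac54L]$. For each $b$ we sort the pairs $(\ell,a)$ by the class of $\ell a$ modulo $b$. Cauchy's inequality gives
\[
|\Sigma|^2\prec\frac{B^2}{L^2}\sum_b\sum_{y\md b}\bigg|\sum_{\substack{\ell\in\mathcal L,\ a\\ \ell a\equiv y\md b}}\alpha_aK(a,b)\bigg|^2 .
\]
Opening the square leads to $\ell_1a_1-\ell_2a_2=db$, where $|d|<\Delta:=LA/B\le L$.

Given $a_1$ and $b$, there are at most $\sum_\ell(\ell,b)\prec L$ triples $(\ell_1,\ell_2,a_2)$ with $\ell_1=\ell_2$. There are also $\prec L$ triples with $\ell_1\ne\ell_2$ and $d=0$, since then $\ell_2\mid a_1$. By \eqref{meansq} these terms contribute $\prec L\rho AB$ to the sum over $b$ and $y$.

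For the other terms write $\omega=(\ell_1,\ell_2,d)$, where $\ell_1\ne\ell_2$ and $0<|d|<\Delta$. Cauchy's inequality in $a_1,a_2$ gives
\begin{equation}\label{amp}
|\Sigma|^2\prec\frac{B^2}{L^2}\bigg(L\rho AB+A\Big(\sum_{\omega,\omega'}\mathcal C(\omega,\omega')\Big)^{1/2}\bigg).
\end{equation}
Here, with $b=(\ell_1a_1-\ell_2a_2)/d$ and $b'=(\ell_1'a_1-\ell_2'a_2)/d'$,
\[
\mathcal C(\omega,\omega')=\sum_{a_1,a_2}K(a_1,b)\overline{K(a_2,b)}\;\overline{K(a_1,b')}K(a_2,b').
\]
Fix $\omega,\omega'$. By symmetry we may take $|d|\le|d'|$.

\emph{Step 3: $\mathcal C$ as a sum over Hecke points.} Let $\pi_1,\dots,\pi_4$ be the rational matrices that send $(a_1,a_2)$ to $(a_1,b)$, $(a_2,b)$, $(a_1,b')$, $(a_2,b')$ respectively. Put
\[
(p_i)=(\ell_2,\ell_1,\ell_2',\ell_1'),\qquad (d_i)=(d,d,d',d'),\qquad (k_i)=(k,\overline k,\overline k,k).
\]
Then $\det\pi_i=-p_i/d_i$, and no $p_i$ divides $dd'$.

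A \emph{line modulo $m$} will mean a cyclic subgroup of order $|m|$ in $(\Z/m\Z)^2$. Let $\mathcal X$ be the set of sextuples of lines modulo $p_1,p_2,p_3,p_4,d,d'$. Put $D=p_1p_2p_3p_4|dd'|$. Then $q\nmid D$, the group $\GL(\Z/D\Z)$ acts on $\mathcal X$, and $|\mathcal X|\prec D$. For $x\in\mathcal X$ define
\[
\Lambda_i(x)=p_i^{-1}\{v\in\Z^2:\ v\text{ lies on the lines of $x$ attached to $p_i$ and $d_i$}\}.
\]
This lattice has covolume $|d_i|/p_i$. Since $p_1\ne p_2$, the intersection $\Lambda_0(x)$ of the four lattices consists of the $v\in\Z^2$ on the lines modulo $d$ and $d'$. Its covolume is at least $[d,d']$.

We have
\[
\ell_2\Z^2\pi_1^{-1}=\{v\in\Z^2:\ \ell_2\mid v_1,\ d\mid\ell_1v_1-\ell_2v_2\},
\]
and similarly for the other $\pi_i$. So there is an $x_0\in\mathcal X$ with $\Lambda_i(x_0)=\Z^2\pi_i^{-1}$ for $i=1,\dots,4$. Define
\[
f(x,g)=\sum_uF_u(g),\qquad F_u(g)=\prod_{i=1}^4k_i\bigg(\begin{pmatrix}u\\u_i^*\end{pmatrix}g\pi_i\bigg).
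\]
Here $u$ runs over the vectors that are primitive in all four $\Lambda_i(x)$, and $u_i^*\in\Lambda_i(x)$ is any vector with $\det(u,u_i^*)=-d_i/p_i$. The choice of $u_i^*$ does not matter, and $f$ has the invariance required in Lemma \ref{hecke}. We claim that
\begin{equation}\label{Csum}
\mathcal C(\omega,\omega')=\sum_{\gamma\in\SL(\Z)\backslash\G(\Z)}f(x_0\gamma^{-1},\gamma).
\end{equation}

Indeed, $\Lambda_i(x_0\gamma^{-1})\gamma=\Lambda_i(x_0)\cap p_i^{-1}\Z^2\gamma$ has index $q$ in $\Lambda_i(x_0)$. In a nonzero term the integer vector $(a_1,a_2)=u\gamma$ has entries in $(0,q)$. So it is primitive in this sublattice if and only if it is primitive in $\Lambda_i(x_0)$, that is, if and only if $(a_1,a_2)\pi_i$ is a pair of coprime integers. The argument of $k_i$ is then a matrix in $\G(\Z)$ with this pair as its top row. Each $(a_1,a_2)$ lies in exactly one of the $q+1$ lattices $\Z^2\gamma$, and \eqref{Csum} follows.

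\emph{Step 4: the mean and the mean square of $f$.} If $F_u(g)\ne0$, then $ug$ is a primitive vector of $\Lambda_0(x)g$ in the parallelogram
\[
|y_1|\le2A,\qquad |\ell_1y_1-\ell_2y_2|\le2|d|B.
\]
The ratio of its area to the covolume is $O(\sigma)$, where by \eqref{sizes}
\[
\sigma=\frac{AB|d|}{qL[d,d']}=\frac{A^2(d,d')}{q\Delta|d'|}\ll1 .
\]
By Lemma \ref{known}(i), the number of $u$ satisfying these conditions is $O(1)$ and has mean $O(\sigma)$. In particular $|f|^2\ll\sum_u|F_u|^2$.

Let $U_u\in\SL(\Z)$ be the map $v\mapsto v+\det(u,v)u$. It fixes $u$ and commutes with the stabilizer of $u$ in $\Gamma(D)$. Unfolding the sum over each $\Gamma(D)$-orbit of $u$ shows that the mean of $\sum_uF_u(g)$ is unchanged if $F_u(g)$ is replaced by the average of $F_u(U_u^cg)$ over $c$ modulo $p_1p_2p_3p_4$. The same holds for $|F_u|^2$. Now
\[
\begin{pmatrix}u\\u_i^*\end{pmatrix}U_u^c=n\Big(-\frac{cd_i}{p_i}\Big)\begin{pmatrix}u\\u_i^*\end{pmatrix},
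\]
so the $i$th factor of $F_u(U_u^cg)$ depends only on $c$ modulo $p_i$. Its average is zero, because $p_i\nmid d_irh$. By \eqref{hyp}, its squared modulus has average $\prec\rho$ and maximum $\prec L\rho$. Factors that belong to different primes are independent, by the Chinese remainder theorem.

Let $\nu\in\{2,3,4\}$ be the number of distinct $p_i$. If $\nu>2$, some prime occurs only once, and $\langle f\rangle=0$. If $\nu=2$, each prime occurs twice, and we use Cauchy's inequality on each pair. Thus
\[
\langle f(x,\cdot)\rangle\prec\rho^2\sigma\mathbf 1_{\nu=2},\qquad \langle|f(x,\cdot)|^2\rangle\prec L^{4-\nu}\rho^4\sigma .
\]

Differentiating $f$ along $X$ differentiates $k_i$ along $\pi_i^{-1}X\pi_i$. The matrix $\pi_i\sm100{A/B}$ has entries $O(\Delta/|d_i|)$ and determinant of size $\asymp\Delta/|d_i|$. So for bounded $X$, the operator $\pi_i^{-1}X\pi_i$ is a combination of $(A,B)$-derivatives of order one with coefficients $O(\Delta/|d|)$. The argument just given therefore also shows that
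\[
\langle|\mathcal Df(x,\cdot)|^2\rangle\prec L^{4-\nu}\rho^4\sigma\,(\Omega\Delta/|d|)^{2j}
\]
for $(1,1)$-derivatives $\mathcal D$ of order $j\le2$.

\emph{Step 5: conclusion.} Lemma \ref{hecke} and \eqref{Csum} give
\begin{align*}
\mathcal C(\omega,\omega')&\prec q\rho^2\sigma\mathbf 1_{\nu=2}+q^{1/2+\vartheta}\rho^2L^{4-\nu/2}|dd'|^{1/2}\sigma^{1/2}(\Omega\Delta/|d|)^{3/2}\\
&=\rho^2A^2\frac{(d,d')}{\Delta|d'|}\mathbf 1_{\nu=2}+q^\vartheta\rho^2AL^{4-\nu/2}\Omega^{3/2}\frac{\Delta(d,d')^{1/2}}{|d|}.
\end{align*}
There are $O(L^\nu)$ choices of the primes with a given $\nu$. Summing also over $0<|d|\le|d'|<\Delta$, we obtain
\[
\sum_{\omega,\omega'}\mathcal C(\omega,\omega')\prec\rho^2\big(A^2L^2+q^\vartheta AL^6\Delta^2\Omega^{3/2}\big).
\]
With $\Delta=LA/B$ and $\Omega\asymp LB/A$, the inequality \eqref{amp} becomes
\[
|\Sigma|^2\prec\rho AB\Big(\frac{B^2}L+q^{\vartheta/2}L^{11/4}(AB)^{3/4}\Big).
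\]
By the definition of $L$ and by \eqref{param}, both terms in the bracket are $O(q^{1-3\eta}B/P)$.
\end{proof}

\section{Proof of Theorem \ref{mthm}}

\subsection{Division into ranges}

By Lemma \ref{reduce} and Remark \ref{circle}, it suffices to prove that
\begin{equation}\label{goal}
\mathcal S\prec q^{-\eta/4}
\end{equation}
for $A,B\le P$, $MN\le q$ and $M,N\ge q^{-10}$. Exchanging $(a,m)$ with $(b,n)$ if necessary, we assume that $M\le N$. If $ABMN\le q^{2-\eta/2}$, then \eqref{goal} follows from \eqref{triv}. So suppose that
\begin{equation}\label{large}
ABMN>q^{2-\eta/2}.
\end{equation}
We call the range \emph{balanced} if $M\ge q^{1-\eta}/P$, and \emph{unbalanced} otherwise.

\subsection{The balanced range}

We prove \eqref{goal} for the sum over coprime $a,b$, for all $A,B\le P$ and without using \eqref{large}. This is enough, because the pairs with greatest common divisor $t$ then contribute $\prec q^{-\eta/4}/t$. If $AB\le q^{1-\eta}$ we use \eqref{triv}. Otherwise $A,B\ge q^{1-\eta}/P$, and we apply Proposition \ref{prop2} with
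\[
k(g)=\sum_{0<|r|,|h|<L}W_\Psi(r,h;g),\qquad \rho=\frac{MN}q\le1 .
\]
By \eqref{freq}, $k$ has the required frequencies.

Let $g$ have rows $u,u^*$, with $u\in[A/2,4A]\times[B/2,4B]$. Put
\[
R=\frac{AM+BN}q,\qquad H=\frac AN+\frac BM\asymp\|u\| .
\]
Then $R/H=\rho$. Since $q^{1-\eta}/P\le M\le N\le Pq^\eta$, we have $R,H\le2Lq^{-2\eta}$. The terms $W_\Psi(r,h;g)$ with $|r|>q^\eps R$ or $|h|>q^\eps H$ have negligible sum, by rapid decay and integration by parts. Up to negligible errors we therefore have $K=K_\Psi$ on coprime pairs, and
\[
k(g)=\sum_{v\in\Z^2g\setminus\Z u}\Psi(v)-\sum_{r\ne0}\int_\R\Psi(\tau u+ru^*)\,d\tau .
\]
The second sum is $\prec R/H=\rho$. In the first we group the multiples of each primitive vector and use \eqref{line}. This gives $k(g)\prec\rho+\mathcal N(g)$, where $\mathcal N(g)$ counts the primitive vectors $v\ne\pm u$ of $\Z^2g$ with $\|v\|\le q^\eps$. By Lemma \ref{known}(i), $\mathcal N(g)\prec1$.

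A vector counted by $\mathcal N(n(c/\ell)g)$ has the form $(j+rc/\ell)u+ru^*$ with $0<|r|\ll q^\eps R$, and so $\ell\nmid r$. Fix $r$. As $j\in\Z$ and $c$ modulo $\ell$ vary, $j+rc/\ell$ runs once through $\ell^{-1}\Z$, and it must lie in an interval of length $\prec1/H$. Since $H\le\ell$,
\[
\frac1\ell\sum_{c\md\ell}\mathcal N(n(c/\ell)g)\prec\frac R\ell\Big(1+\frac\ell H\Big)\ll\rho .
\]
This proves \eqref{hyp} for derivatives of order zero.

An $(A,B)$-derivative of order one acts on $k$ by replacing $\Psi$ with one of
\[
(n\partial_n-m\partial_m)\Psi,\qquad \tfrac BA\,n\partial_m\Psi,\qquad \tfrac AB\,m\partial_n\Psi .
\]
These functions still vanish at the origin and have integral zero on lines through it. They obey the same bounds as $\Psi$ up to a factor $BN/(AM)+AM/(BN)$. This factor is $O(\Omega)$, because $1\le N/M\le q/M^2\le L$. We used no other property of $\Psi$, so \eqref{hyp} holds for orders one and two as well.

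Proposition \ref{prop2} now bounds the coprime part of $\mathcal S$ by $q^{-3\eta/2+\eps}$, which suffices.

\subsection{The unbalanced range}

Here \eqref{large} gives
\begin{equation}\label{unb}
AM\le q^{1-\eta},\qquad BN\ge q^{1+\eta/2}.
\end{equation}
By \eqref{decomp} and \eqref{diag}, replacing $K_\Psi$ with $\Theta_\Psi$ changes $\mathcal S$ by $\prec(AM/BN)^{1/2}\le q^{-3\eta/4}$. Since $\Phi(2v)$ has the same form as $\Phi(v)$, it is enough to treat $\Theta_\Phi$. Put
\[
T(y)=\sum_{\substack{b\sim B,\ n\\ bn\equiv y\md q}}\beta_bw_2\Big(\frac nN\Big),\qquad S=\lfloor q^{\eta/2}\rfloor ,
\]
and introduce the Fej\'er kernel
\[
F(\xi)=\bigg|\frac1S\sum_{0\le s<S}e(s\xi)\bigg|^2=\sum_{|s|<S}c_se(s\xi),\qquad 0<c_s\le c_0=\frac1S .
\]
We have $F(am/q)\gg1$ for $|m|\le q^\eps M$. Cauchy's inequality and the divisor bound give
\[
\bigg|\sum_{a,b}\alpha_a\beta_b\Theta_\Phi(a,b)\bigg|^2=\bigg|\sum_{a,m}\alpha_aw_1\Big(\frac mM\Big)T(am)\bigg|^2\prec AM\,\mathcal V,
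\]
where $\mathcal V=\sum_{y\md q}F(y/q)|T(y)|^2$. Thus \eqref{goal} will follow from
\begin{equation}\label{V}
\mathcal V\prec BN/S .
\end{equation}

\emph{Case 1: $N>Pq^\eta$.} Put $H=q/N$, so that $BH\le q^{1-\eta}$ and $H\le Bq^{-\eta/2}$. Poisson summation gives
\[
T(y)=\frac1H\sum_{b,h}\beta_b\widehat w_2\Big(\frac hH\Big)e\Big(\frac{hy\overline b}q\Big).
\]
Hence $\mathcal V\prec qZ/(SH^2)$, where $Z$ is the number of solutions of
\[
h\overline b-h'\overline{b'}\equiv s\md q,\qquad b,b'\sim B,\quad 0<|h|,|h'|\le q^\eps H,\quad |s|<S .
\]
If $s=0$, then $hb'=h'b$, which has $\prec BH$ solutions. For $s\ne0$ we follow the proof of \cite[Proposition 3.2]{BPRZ} and write the congruence as
\[
(sb-h)(sb'+h')\equiv-hh'\md q .
\]
The left side is a nonzero integer of size $O(S^2B^2)$. Its value, together with $h$ and $h'$, determines $s,b,b'$ in $\prec1$ ways. So there are $\prec H^2(1+S^2B^2/q)\ll BH$ such solutions. Therefore $Z\prec BH$, and \eqref{V} follows.

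\emph{Case 2: $N\le Pq^\eta$.} We open the square and call the two copies of $(b,n)$ by the names $(a,m)$ and $(b,n)$. Then
\[
\mathcal V=\sum_{|s|<S}c_s\sum_{a,b\sim B}\beta_a\overline{\beta_b}\,\Theta_{\Phi_{sa}}(a,b),
\]
where
\[
\Phi_\lambda(n,m)=w_2\Big(\frac mN\Big)\overline{w_2\Big(\frac nN\Big)}e\Big(\frac{\lambda m}q\Big).
\]
We expand $\Theta$ into the terms $W(r,h)$ and consider three kinds.

The terms with $r=0$ make up the solutions of $am=bn$. After summing over $s$, and since $BN\ge q$, they contribute
\[
\prec\sum_{0<|y|\le q^\eps BN}F(y/q)\prec BN/S .
\]

The terms with $r\ne0$ and $h=0$ are negligible if $s\ne0$. This follows by integration by parts, since $|s|aN/q\ge q^{\eta/2}$ by \eqref{unb}. If $s=0$, they add up to $\sum_j\Phi_0^\vee(ju)-\int\Phi_0(\tau u)\,d\tau$, and the integral is $\prec N\gcd(a,b)/B$. By \eqref{diag} the total over $a,b$ is $\prec BN$, and it carries the weight $c_0=1/S$.

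For the terms with $rh\ne0$, fix $s$ and $t=\gcd(a,b)$, and put $B_0=B/t$. We apply Proposition \ref{prop2}, with both lengths equal to $B_0$, to
\[
k(g)=\sum_{0<|r|,|h|<L}W_{\Phi_{stu_1}}(r,h;g),
\]
where $(u_1,u_2)$ is the top row of $g$. For $u_1,u_2\asymp B_0$ each $W$ is $\prec N/B_0$, and we may discard those outside the ranges
\begin{equation}\label{box}
|r|\le q^\eps\frac{B_0N}q,\qquad \Big|h-\frac{stu_1u_2}q\Big|\le q^\eps\frac{B_0}N .
\end{equation}
As $r\neq0$, we may assume that $B_0\ge q^{1-\eta}/N\ge q^{1-2\eta}/P$. Since $B/N\le B^2/q$, the ranges \eqref{box} force $|r|,|h|\ll Lq^{-\eta}$. So the truncation at $L$ is harmless.

Apart from factors $q^\eps$, the number of pairs $(r,h)$ in \eqref{box} with $r\neq0$ is at most
\[
E=\frac{B_0N}q\Big(1+\frac{B_0}N\Big)\ll B_0Pq^{\eta-1}\le L .
\]
We split according to the signs of $r$ and $h$, and use \eqref{freq}, orthogonality and Lemma \ref{known}(ii). This gives
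\[
\frac1\ell\sum_{c\md\ell}|k(n(c/\ell)g)|^2\prec\frac{N^2}{B_0^2}\,E\ll\rho:=\frac{N^2P}{B_0}\,q^{\eta-1}.
\]
Each derivative of $k$ leaves the phase $e(stu_1m/q)$ in place. It changes the amplitude into another rapidly decaying smooth function of $(n/N,m/N)$, larger by a factor $\prec1+|s|BN/q\ll L$. Hence \eqref{hyp} holds with $\Omega=L$.

Proposition \ref{prop2} bounds the contribution of the pair $(s,t)$ by
\[
\prec c_s\big(\rho B_0^3P^{-1}q^{1-3\eta}\big)^{1/2}=c_s\,\frac{BN}t\,q^{-\eta}.
\]
Summing over $s$ and $t$ proves \eqref{V}. This completes the proof of Theorem \ref{mthm}, with any $\delta_0<\eta/4$.

\section{Proof of Theorem \ref{thm2}}

Put $P=Q^\kappa$. Fix admissible functions $w_1,w_2$, coefficients $\alpha_a,\beta_b\prec1$, and lengths $A,B\le P$ and $M,N\ge(2Q)^{-10}$ with $MN\le2Q$, all independent of $q$. We shall show that for primes $q\in[Q,2Q]$,
\begin{equation}\label{avg}
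\frac1{\sqrt{ABMN}}\sum_{\substack{a\sim A,\ b\sim B\\(a,b)=1}}\alpha_a\beta_bK_\Phi(a,b)\prec Q^{-\delta}+\mathcal E(q),\qquad \sum_q\mathcal E(q)^2\prec P^2Q^{2\delta-1}.
\end{equation}
By Minkowski's inequality, a bound of this shape survives the sum over $\gcd(a,b)$, the sums and integrals in Lemma \ref{reduce}, and the mean in Remark \ref{circle}, where we use $\log Q$ in place of $\log q$. So $I_{\alpha,\beta}-\mathcal M_{\alpha,\beta}$ satisfies such a bound too. We then have $\mathcal E(q)\le Q^{-\delta}$ with $\prec Q^{2\kappa-1+4\delta}$ exceptions, and the theorem follows on increasing $\delta$ slightly.

To prove \eqref{avg} we pass to characters modulo $b$, in the spirit of the divisor switching in \cite{CIS}. By symmetry let $AM\le BN$. Put $R=BN/Q$, so that $ABMN=QAMR$ and $MR\le2B$. With $\phi_r(y)=w_1(y/M)w_2((ay-qr)/(bN))$, formula \eqref{Kphys} reads
\[
K_\Phi(a,b)=\sum_{r\ne0}\bigg(\sum_{am\equiv qr\md b}\phi_r(m)-\frac1b\int_\R\phi_r(y)\,dy\bigg),
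\]
and only $|r|\le Q^\eps R$ matters. The congruence forces $(m,b)=(r,b)$. Call this number $t_1$, replace $m,r$ by $t_1m,t_1r$, and detect the congruence with the characters modulo $b_1=b/t_1$.

We take the principal character together with the integral, and bound their contribution to $K_\Phi$ in two ways. First, the total variation of $\phi_r$ is $\prec1$, so M\"obius inversion gives
\[
\frac1{\varphi(b_1)}\sum_{(m,b_1)=1}\phi_{t_1r}(t_1m)-\frac1b\int_\R\phi_{t_1r}(y)\,dy\prec\frac{t_1}B .
\]
Summing over $r$ and $t_1\mid b$ gives $\prec R/B$. Secondly, $\widehat w_2(0)=0$ implies that $\sum_{r\ne0}w_2(y-r/Y)\prec1$ uniformly in $y\in\R$ and $Y>0$. By M\"obius inversion the same holds under the condition $(r,b_1)=1$. Summing over $r$ first thus gives $\prec M/B$. The contribution to the left side of \eqref{avg} is therefore
\[
\prec\frac{A\min\{M,R\}}{\sqrt{QAMR}}\le\Big(\frac AQ\Big)^{1/2}\le Q^{-\delta}.
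\]

Every other character is induced by a primitive character $\psi$ of conductor $c>1$, where $b=t_1t_2c$. Fix $t_1,t_2$ and put $C=B/(t_1t_2)$. The remaining coprimality conditions are $(a,t_1t_2)=(mr,t_2)=1$. We fix the signs of $m$ and $r$ and insert smooth dyadic partitions
\[
|m|\asymp M_1\prec M/t_1,\qquad |r|\asymp R_1\prec R/t_1.
\]
On these ranges the weight $\phi_{t_1r}(t_1m)$ has all its derivatives $\prec1$ with respect to the logarithms of $a,|m|,|r|,c,q$. Mellin inversion separates these variables at a cost $Q^\eps$. We are left with sums
\[
Z(q)=\sum_{\substack{c\sim C\\c>1}}\ \sideset{}{^*}\sum_{\psi\md c}\overline\psi(q)z_\psi,\qquad z_\psi\prec\frac{|D_1(\psi)D_2(\psi)D_3(\psi)|}{t_2C},
\]
in which $z_\psi$ does not depend on $q$. The $D_i$ are character sums of lengths $\asymp A,M_1,R_1$ with coefficients $\prec1$. The coefficients of $D_2$ and $D_3$ are smooth, apart from coprimality to $t_2$.

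We use the large sieve inequality \cite[Theorem 7.13]{IK},
\[
\sum_{c\le C}\ \sideset{}{^*}\sum_{\psi\md c}\bigg|\sum_{n\le Y}x_n\psi(n)\bigg|^2\ll(C^2+Y)\sum_{n\le Y}|x_n|^2,
\]
and its dual. We also use the fourth moment bound \cite[Theorem 10.1]{M},
\[
\sideset{}{^*}\sum_{\psi\md c}\int_{-Y}^Y|L(\tfrac12+iy,\psi)|^4dy\ll(cY)^{1+\eps}\qquad(Y\ge2).
\]
By Mellin inversion it gives $\sum_{c,\psi}|D_2|^4\prec C^2M_1^2$ and $\sum_{c,\psi}|D_3|^4\prec C^2R_1^2$.

If $C\le Q^{1/2-\delta}$, then H\"older's inequality shows that for every $q$,
\[
Z(q)\prec\frac{(C^2+A)^{1/2}(AM_1R_1)^{1/2}}{t_2}\prec\frac{Q^{-\delta}\sqrt{ABMN}}{t_1t_2}.
\]
If $C>Q^{1/2-\delta}$, we apply the dual large sieve in $q$. We then apply the large sieve to $D_1D_2D_3$, whose length is $\prec AMR\ll P^2$. This gives
\[
\sum_q|Z(q)|^2\prec\frac{Q+C^2}{t_2^2C^2}\,P^2AM_1R_1\prec\frac{P^2Q^{2\delta-1}ABMN}{(t_1t_2)^2}.
\]
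Summing over $t_1,t_2$ with Minkowski's inequality proves \eqref{avg}, and with it Theorem \ref{thm2}.

\end{document}
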